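\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cay}{\mathcal{C}}
\newcommand{\mx}{\mathsf{M}}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\SHam}{SHam}
\DeclareMathOperator{\sdiff}{SDiff}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Hamiltonian diffeomorphism groups and supergroups\\ of finite differentiability}
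\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using a spectral gap for the action of the unitary group on projective space we prove that the group of Hamiltonian diffeomorphisms of class $C^r$ of a closed connected symplectic manifold is simple for every integer $r\geq 1$. Thus Banyaga's theorem, which fails for homeomorphisms of surfaces, holds as soon as there is one continuous derivative. As an application, we describe normal subgroups and abelian quotients of the Hamiltonian supergroup of class $C^r$ of a compact symplectic supermanifold.
\end{abstract}

\section{Introduction}

Much of what is known about the algebraic structure of diffeomorphism groups rests on simplicity theorems. Building on work of Epstein \cite{Epstein}, Thurston \cite{Thurston} proved such a theorem for smooth diffeomorphisms, Banyaga \cite{Banyaga} for smooth Hamiltonian diffeomorphisms and Rybicki \cite{Rybicki} for smooth contactomorphisms. Finite differentiability requires different methods. They were found by Mather \cite{Mather} for diffeomorphisms of class $C^r$, $r\neq\dim M+1$, and by Tsuboi \cite{Tsuboi} for contactomorphisms of low class.

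For Hamiltonian diffeomorphisms of class $C^r$ we know of no such theorem for any integer $r\geq1$, even on surfaces (cf.\ the survey \cite{Bounemoura}). Banyaga's proof passes through a small divisor problem, which loses derivatives, and its recent local refinement by Edtmair \cite{Edtmair} also concerns the smooth class. Mather's proof conjugates by dilations, which are not symplectic. Nor is the answer evident, since for $r=0$ the group of a compact surface is \emph{not} simple \cite{CGHS,CGHMS}. Supergeometry inherits this gap. Sachse and Wockel \cite{SW} constructed the diffeomorphism supergroup and decomposed it into nilpotent factors and an underlying group, in which the analytic difficulties are concentrated. The structure of its symplectic counterpart therefore depends on the classical question.

Our main result is that for every closed connected symplectic manifold $M$ and every integer $r\geq 1$ the group $\Ham^r(M)$ is simple (Theorem \ref{thm:simple}). It follows from a local statement without loss of derivatives: a symplectic diffeomorphism supported in a ball, with $C^r$-norm $\eps$ and Calabi invariant zero, is a product of a bounded number of commutators of elements of $C^r$-norm $O(\sqrt\eps)$ (Theorem \ref{thm:local}). We then turn to the Hamiltonian supergroup of class $C^r$ and show that the only abelian invariant contributed by its higher points is the Berezin integral (Theorem \ref{thm:super}).

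To prove the local statement we reduce the norm of a diffeomorphism without changing its class modulo commutators. Random translations make the top derivative small outside a set of small measure, and the spectral gap of Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}, which extends that of Bourgain and Yehudayoff \cite{BY}, disperses what remains. Both steps need factorizations into many small symplectic factors. These are hardest to obtain for $r=1$, where we construct them only modulo commutators. Norm reduction by rolling up is Mather's idea. The infinite products which close the argument go back to Fathi \cite{Fathi}, see also \cite{LeRoux}, and expansion was used to rearrange measurable sets in \cite{GMP}.

\section{Symplectic diffeomorphisms of class $\boldsymbol{C^r}$}

We fix integers $m,r\geq1$ and review the local theory to the extent that we need it.

\subsection{Norms and lengths}

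Let $\omega$ be the standard form on $\R^{2m}$, let $\lambda=\frac12\omega(z,dz)$, and define $X_H$ by $\omega(X_H,\cdot)=dH$. Balls are closed, $\B$ is the unit ball, and $cB$ is the ball concentric with $B$ whose radius is $c$ times as large. We write $G$ for the group of compactly supported symplectic $C^r$-diffeomorphisms of $\R^{2m}$ and $G(B)$ for the subgroup supported in $B$. For diffeomorphisms $f$ and functions $S$ we put
\[
\|f\|=\sup|D^r(f-\id)|,\qquad \|S\|=\sup|D^{r+1}S|.
\]
The letter $C$ denotes constants which depend only on $m$ and $r$. Constants in $O(\cdot)$ may also depend on auxiliary parameters. These are always chosen before $\eps$, and \emph{$\eps$ is assumed to be sufficiently small in terms of all of them}.

Supports will lie in balls of radius $O(1)$, so the norms control the lower derivatives. For $f,g$ of small norm the chain rule gives
\begin{align}
D^r(fg-\id)&=D^r(f-\id)\circ g+D^r(g-\id)+O(\|f\|\,\|g\|),\label{eq:prod}\\
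D^r(fg^{-1}-\id)&=D^r(f-g)\circ g^{-1}+O(\|g\|\sup|D^r(f-g)|).\label{eq:quot}
\end{align}
Moreover $\|\varphi f\varphi^{-1}\|=O(\|f\|)$, uniformly for $\varphi^{\pm1}$ bounded in $C^{r+1}$. The rescaled map $f^{\langle\ell\rangle}(z)=\ell f(z/\ell)$ is symplectic if $f$ is, and has norm $\ell^{1-r}\|f\|$. A \emph{translate} of $f$ is its conjugate by a translation. An infinite product of elements of $G(B)$ with disjoint supports and small norms tending to zero converges in $G(B)$.

We say that $h$ has \emph{length} at most $\eps$ in $B$ if it is the time-one map of the flow $h_t$ of a Hamiltonian $H_t$ supported in $B$ with $\|H_t\|\leq\eps$. Here $t\mapsto H_t$ may be any uniform limit of step functions with values in $C^{r+1}$. Then
\begin{equation}\label{eq:flow}
D^r(h-\id)=\int_0^1(D^rX_{H_t})\circ h_t\,dt+O(\eps^2).
\end{equation}
Length is subadditive and invariant under inversion. Subdividing time shows that, for every $L$, the map $h$ is a product of $L$ elements of $G(B)$ of norm at most $C\eps/L$.

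\subsection{Generating functions and the Calabi invariant}\label{sect:gen}

The \emph{action} of $f\in G$ is the compactly supported function $A_f$ with $dA_f=f^*\lambda-\lambda$. Since $A_{fg}=A_f\circ g+A_g$, the Calabi invariant $\Cal(f)=\int A_f$ is a homomorphism. For a flow as above,
\begin{equation}\label{eq:action}
A_h=\int_0^1\bigl(H_t+\lambda(X_{H_t})\bigr)\circ h_t\,dt .
\end{equation}
We say that $f$ and $g$ \emph{agree} at a point if they have the same $r$-jet and the same action there. This notion is compatible with composition and inversion.

Let $f\in G(B)$ be small, let $x=\frac12(z+f(z))$ be the \emph{midpoint} of $z$, and put $y=f(z)-z$. Then $f^*\lambda-\lambda=\omega(y,dx)+\frac12d(\omega(x,y))$. Hence $y=X_S(x)$ for a unique $C^{r+1}$-function $S$ supported in $B$, that is,
\[
f=f_S:=(\id+\tfrac12X_S)\circ(\id-\tfrac12X_S)^{-1}.
\]
The map $S\mapsto f_S$ is a homeomorphism from a neighbourhood of zero onto a neighbourhood of the identity in $G(B)$. We have $A_f(z)=S(x)-\frac12x\cdot\nabla S(x)$ and
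\begin{equation}\label{eq:gen}
D^r(f_S-\id)(z)=D^rX_S(x)+O(\|S\|^2),\qquad \Cal(f_S)=(m+1)\int S+O(\|S\|^2).
\end{equation}
Two maps $f_S,f_T$ agree at $z$ if and only if $S$ and $T$ have the same $(r+1)$-jet at the midpoint of $z$.

If $\chi_1,\dots,\chi_p$ is a partition of unity on $B$ and $S_\nu=(\chi_1+\dots+\chi_\nu)S$, then $f_S$ is the product of the maps $f_{S_{\nu-1}}^{-1}f_{S_\nu}$, and these are supported within distance $O(\|S\|)$ of $\supp\chi_\nu$. We refer to this as \emph{fragmentation}. In particular, for fixed $0<t\leq1$, every sufficiently small $f\in G(3\B)$ is a product of at most $Ct^{-2m}$ maps of norm at most $Ct^{-r-1}\|f\|$, each supported in a ball of radius $t$.

\subsection{Calculating modulo commutators}

We write $[a,b]=aba^{-1}b^{-1}$.

\begin{dfn}
For $f,f'\in G$ of norm $O(\eps)$ we write $f\approx_\eps f'$, or simply $f\approx f'$, if $ff'^{-1}$ is a product of $O(1)$ commutators of elements of $G$ of norm $O(\sqrt\eps)$, supported in a common ball of radius $O(1)$. The relation holds \emph{within} a set if these elements are supported in it.
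\end{dfn}

By \eqref{eq:prod} we may chain, invert and multiply $O(1)$ such relations, and we may reorder a product of $O(1)$ factors of norm $O(\eps)$. None of this enlarges supports. Any finite number of relations which hold within disjoint sets, with uniform constants, may be multiplied as well.

\begin{lemma}\label{lem:conj}
Let $h\in G$ have norm $O(\eps)$.
\begin{enumerate}
\item[(a)] Let $\gamma^s$ be a flow in $G$ which for $|s|\leq1$ is bounded in $C^{r+1}$ and satisfies $\|\gamma^s\|=O(|s|)$. Then $\gamma^1h\gamma^{-1}\approx h$ within the union of the supports of $h$ and of the flow.
\item[(b)] If $B$ has radius $1$ and $h,\varphi\in G(B)$, with $\varphi$ bounded in $C^{r+1}$, then $\varphi h\varphi^{-1}\approx h$ within $5B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $p=\lceil\eps^{-1/2}\rceil$, $a=\gamma^{1/p}$, $h_j=a^jha^{-j}$ and $k=h_0\cdots h_{p-1}$. Then $a$ and $k$ have norm $O(\sqrt\eps)$. From $aka^{-1}=h^{-1}kh_p$ we obtain $h_ph^{-1}=[k^{-1},ha]$, which proves (a).

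For (b) take a smooth Hamiltonian flow in $5B$ whose time-one map $\gamma$ moves $B$ off itself. Then $\varphi$ commutes with $\gamma^{-1}h\gamma$, so $\varphi h\varphi^{-1}$ is the conjugate of $\gamma^{-1}h\gamma$ by $\varphi\gamma\varphi^{-1}$. Now apply (a) twice.
\end{proof}

In particular $h$ is equivalent to its translates by vectors of size $O(1)$. The control of norms in the definition allows us to combine infinitely many relations.

\begin{lemma}\label{lem:stack}
Let $R\geq 1$, and let $\eta_k>0$ be such that $4^{k(r-1)}\eta_k$ is $O(\eps)$ and tends to zero. Suppose that $f_k\in G(\B)$ and $p_k\in G(R\B)$ have norm $O(\eta_k)$ and that
\[
f_k\approx_{\eta_k}p_k\,f_{k+1}^{\langle1/2\rangle}\quad\text{within }R\B,
\]
uniformly in $k\geq0$. Then $f_0\approx_\eps\prod_k\hat p_k$, where the $\hat p_k$ are translates of the maps $p_k^{\langle2^{-k}\rangle}$ to pairwise disjoint balls of radius $2^{-k}R$ in $11R\B$.
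\end{lemma}

\begin{proof}
Fix $v$ with $|v|=10R$. Let $\hat f_k,\hat p_k$ arise from $f_k,p_k$ by translating by $v$ and then rescaling by $2^{-k}$. The translation from $v+\frac12\B$ to $\frac12v+\frac12\B$ is realized by a flow in the shell $\Sigma=\{4R\leq|z|\leq11R\}$. By Lemma \ref{lem:conj} we get $\hat f_k=c_k\hat p_k\hat f_{k+1}$, where $c_k$ is a product of $O(1)$ commutators of elements of norm $O(2^{k(r-1)}\sqrt{\eta_k})$, and everything is supported in $2^{-k}\Sigma$.

The shells $2^{-k}\Sigma$ with $k$ of a fixed parity are disjoint. We may thus form the products over all even and over all odd $k$, and find
\[
\hat f_{\rm ev}=c_{\rm ev}\,\hat p_{\rm ev}\,\hat f_{\rm odd},\qquad
\hat f_{\rm odd}=c_{\rm odd}\,\hat p_{\rm odd}\,\hat f_0^{-1}\hat f_{\rm ev}.
\]
Here $c_{\rm ev}$ and $c_{\rm odd}$ are products of $O(1)$ commutators of elements of norm $O(\sqrt\eps)$. It follows that $f_0\approx\hat f_0=c_{\rm ev}\hat p_{\rm ev}c_{\rm odd}\hat p_{\rm odd}\approx\hat p_{\rm ev}\hat p_{\rm odd}$.
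\end{proof}

\section{Truncation}

In this section we separate a diffeomorphism from the part of it which lives on a set of small measure, and we cut that part into pieces supported in balls.

\subsection{Whitney balls}

For a closed set $F$ let $d_F$ be the distance to $F$. We call $F$ \emph{large} if its complement is bounded and has smaller measure than a ball of radius $1/100$, so that $d_F<1/100$. The complement is then covered by \emph{Whitney balls} $W$, whose radius $\ell_W$ is $1/100$ of the distance from the centre to $F$. They can be divided into $C_0=C_0(m)$ classes, in each of which the balls $50W$ are disjoint. Indeed, a maximal family with disjoint balls $\frac13W$ has these properties, cf.\ \cite[Ch.~VI]{Stein}. Only finitely many radii exceed a given positive number. On the complement of $F$ there is a partition of unity $\phi_W$ with $\supp\phi_W\subset2W$ and $|D^k\phi_W|\leq C\ell_W^{-k}$ for $k\leq r+2$.

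We denote by $\mx u(x)$ the supremum of the averages of $|u|$ over open balls containing $x$. The operator $\mx$ is bounded on $L^2$ \cite[Ch.~I]{Stein}. The set $\{\mx u>\mu\}$ is a union of open balls meeting $\supp u$, so it lies close to $\supp u$ if its measure is small.

\subsection{Truncation of functions and of diffeomorphisms}

Fix an even smooth function $\rho$ supported in $\frac12\B$, with integral $1$ and vanishing moments of orders $1,\dots,r+1$. Put $\rho_j(x)=2^{2mj}\rho(2^jx)$, $\Delta_0T=T*\rho_0$ and $\Delta_jT=T*(\rho_j-\rho_{j-1})$ for $j\geq1$. The next lemma is a version of Lipschitz truncation \cite{AF}.

\begin{lemma}\label{lem:trunc}
Let $0\leq s\leq r+1$, let $T\in C^s_c(\R^{2m})$ and let $F$ be large. There is $T^F\in C^s_c(\R^{2m})$, supported within distance $1/50$ of $\supp T$, which has the same $s$-jet as $T$ on $F$, is smooth off $F$, and satisfies there
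\[
|D^sT^F|+d_F\,|D^{s+1}T^F|\leq C\sup\nolimits_F\mx(D^sT).
\]
If $T$ is smooth, then $T^F$ depends continuously on $d_F$, in $C^s$ and locally in $C^\infty$ off $F$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be continuous, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$, and put $\zeta_j=\vartheta(2^jd_F)*\rho_j$. Then $\zeta_j=1$ where $d_F\leq2^{-j}$, $\zeta_j=0$ where $d_F\geq4\cdot2^{-j}$, and $|D^k\zeta_j|\leq C2^{jk}$. Define $T^F=\sum_{j\geq0}\zeta_j\Delta_jT$. This equals $T$ on $F$. Near a point $x$ with $2^{-J-1}\leq d_F(x)<2^{-J}$ we have
\begin{equation}\label{eq:local}
T^F=T*\rho_J+\sum_{J<j<J+4}\zeta_j\Delta_jT .
\end{equation}
By the moment conditions, $\rho_1-\rho_0$ is a sum of $s$-th derivatives of test functions. Hence, for the indices $j$ which occur, $|D^k\Delta_jT(x)|$ is at most $C2^{J(k-s)}$ times the average of $|D^sT|$ over a ball of radius $C2^{-J}$ around $x$. The same holds for $D^k(T*\rho_J)$ if $k\geq s$. This ball meets $F$, which gives the estimate.

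Since $\rho$ reproduces polynomials of degree $s$ and $D^sT$ is uniformly continuous, \eqref{eq:local} also gives $D^k(T-T^F)=o(d_F^{s-k})$ for $k\leq s$, uniformly as $d_F\to0$. So $T-T^F$ is of class $C^s$ and has zero $s$-jet on $F$. For smooth $T$ the defining series converges in $C^s$ uniformly in $F$, which together with \eqref{eq:local} implies the last claim.
\end{proof}

\begin{cor}\label{cor:trunc}
Let $f\in G(3\B)$ have norm at most $\eps$, and let $F$ be a closed set whose complement is bounded and has sufficiently small measure. There is $f^F\in G$ which agrees with $f$ on $F$ and satisfies
\[
\|f^F\|\leq C\sup\nolimits_F\mx\bigl(D^r(f-\id)\bigr)+C\eps^2 .
\]
It is supported within distance $1/50$ of any ball supporting $f$. If $r=1$, then $|D^2f^F|\leq C\eps/d_F$ off $F$.
\end{cor}

\begin{proof}
Write $f=f_T$, apply Lemma \ref{lem:trunc} with $s=r+1$ to $T$ and the set of midpoints of points of $F$, and let $f^F$ be generated by the result. The claims follow from \eqref{eq:gen}, because bi-Lipschitz maps change $\mx$ and $d_F$ only by bounded factors.
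\end{proof}

\subsection{Cutting along Whitney balls}

For $r=1$ we shall cut infinitely often and cannot afford to lose even a factor $1+\eps$ each time. (Truncation with an arbitrarily small loss was studied in \cite{Muller}.) This is the reason for the last assertion of the following lemma, in which the error $Q$ vanishes in proportion to $u$.

\begin{lemma}\label{lem:cut}
Let $b=f_T$ have norm at most $\eps$ and agree with the identity on a large set $F$. Then $b=b_0\,l_1\cdots l_{2C_0}$, where $\|b_0\|\leq\eps^2$ and each $l_j$ is a finite product, over Whitney balls $W$ of one class, of maps $f_{T_W}^{\pm1}\in G(4W)$ of norm at most $C\eps$. Here $T_W=0$ if $T$ vanishes on $10W$. If $r=1$, then on $4W$
\begin{equation}\label{eq:cut}
D^2T_W=(1-u)D^2T+Q,\qquad 0\leq u\leq1,\quad |Q|\leq C\eps u,
\end{equation}
where $u$ and $Q$ have Lipschitz constants at most $C/\ell_W$ and $C\eps/\ell_W$, respectively.
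\end{lemma}

\begin{proof}
The $(r+1)$-jet of $T$ vanishes on $F$. By Taylor's formula $|D^kT|\leq\eta_W\ell_W^{r+1-k}$ on $50W$ for $k\leq r+1$, where $\eta_W\leq C\eps$ and $\eta_W\to0$ as $\ell_W\to0$. Put $\ell=\sum\ell_W\phi_W$. For a smooth function $0\leq u\leq1$ which equals $1$ near $F$ and satisfies $|D^ku|\leq Cd_F^{-k}$ for $k\leq r+2$, define
\[
T^{[u]}=(1-u)T+(u-u^3)V,\qquad V(x)=\int T\bigl(x-u(x)\ell(x)y\bigr)\rho(y)\,dy .
\]
The value $T^{[u]}(x)$ depends on $u$ only through $u(x)$. It equals $T(x)$ if $u(x)=0$ and vanishes if $u(x)=1$. By the chain rule $|D^kT^{[u]}|\leq C\eta_W\ell_W^{r+1-k}$ on $5W$. In particular $f[u]:=f_{T^{[u]}}$ moves the points of $4W$ by at most $C\eps\ell_W$.

Fix a small $\ell_0>0$. For $0\leq a\leq C_0$ let $1-u_a$ be the sum of the $\phi_W$ over the balls of the first $a$ classes with $\ell_W\geq\ell_0$. Then $f[u_0]=\id$, and $\|T-T^{[u_{C_0}]}\|\to0$ as $\ell_0\to0$. So $b_0=b\,f[u_{C_0}]^{-1}$ has norm at most $\eps^2$ for suitable $\ell_0$. Let $\chi_W$ be a standard cutoff, equal to $1$ on $3W$ and supported in $4W$. For $W$ in class $a$ with $\ell_W\geq\ell_0$ put
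\[
v_W=1-\chi_W(1-u_{a-1}),\qquad v_W'=1-\chi_W(1-u_a).
\]
These two functions differ only in $2W$, and on $3W$ they coincide with $u_{a-1}$ and $u_a$. The latter differ only in the union of these balls $2W$. In view of the bound on displacements,
\[
f[u_{a-1}]^{-1}f[u_a]=\prod_Wf[v_W]^{-1}\cdot\prod_Wf[v'_W].
\]
Multiplying over $a$ gives the factorization.

Now let $r=1$, let $u$ be $v_W$ or $v'_W$, and rescale so that $\ell_W=1$. From $T^{[u]}=T+u(V-T)-u^3V$ we find, with $\odot$ denoting the symmetric product,
\[
Q=uD^2V+2\,\nabla u\odot\nabla(V-T)+(V-T)D^2u-D^2(u^3V).
\]
The second derivatives of $(x,\sigma)\mapsto\int T(x-\sigma y)\rho(y)dy$ are convolutions of $D^2T$ with test functions at scale $\sigma$. Its $\sigma$-derivative vanishes at $\sigma=0$ because $\rho$ is even. Consequently
\[
|V-T|\leq C\eps u^2,\quad|\nabla(V-T)|\leq C\eps u,\quad|D^2V|\leq C\eps,\quad u|D^3V|\leq C\eps,
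\]
the last where $u>0$. Thus $|Q|\leq C\eps u$, and $|\nabla Q|\leq C\eps$ where $u>0$. As $Q$ is continuous and vanishes where $u=0$, it is Lipschitz with constant $C\eps$.
\end{proof}

\section{Dispersing sets of small measure}

We use the following special case of \cite[Cor.~C]{BIS}, applied to the subgroup of matrices with algebraic entries.

\begin{thm}[Boutonnet--Ioana--Salehi Golsefidy]\label{thm:gap}
Every neighbourhood of the identity in $SU(m+1)$ contains a finite set $\mathcal T$ such that the operator $\frac1{2|\mathcal T|}\sum_{\gamma\in\mathcal T}(\gamma+\gamma^{-1})$ on $L^2(\mathbb{CP}^m)$ has norm at most $\frac12$ on the orthogonal complement of a finite-dimensional subspace.
\end{thm}

It allows us to make many copies of every Whitney ball with comparatively little overlap. The point is that the number of maps required does not depend on the number of scales present.

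\begin{prop}\label{prop:pack}
For every $\kappa>0$ there are an even integer $N\geq1/\kappa$, a number $\delta>0$ and smooth maps $g_1,\dots,g_N\in G(5\B)$, lying in any prescribed $C^{r+2}$-neighbourhood of the identity, with the following property. Every open set $U_0\subset2\B$ of measure at most $\delta$ is contained in an open set $U\subset 2\B$ of measure at most $2|U_0|$ whose complement is large, such that we can
\begin{enumerate}
\item[(a)] assign $N/2$ indices $i$ to each Whitney ball $W$ of $U$ which meets $\frac32\B$, and
\item[(b)] colour the resulting pairs $(W,i)$ with at most $\kappa N$ colours, so that the sets $g_i(12W)$ belonging to different pairs of the same colour are disjoint.
\end{enumerate}
\end{prop}

\begin{proof}
Scale the Fubini--Study form so that $5\B$ embeds symplectically in $\mathbb{CP}^m$. Put $\kappa'=\kappa/(2C_0)$, and let $\alpha>0$ be small in terms of $\kappa'$ and $m$. The $p$-th power $P$ of the operator of Theorem \ref{thm:gap} is the sum of an operator of norm at most $2^{-p}$ and one of finite rank. For $p$ large in terms of $\alpha$ this gives
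\[
\|P1_A\|_{L^2}^2\leq\alpha|A|\qquad\text{for all sets $A$ of sufficiently small measure.}
\]
The operator $P$ is the average of a symmetric list $\gamma_1,\dots,\gamma_N$, which may be taken as close to the identity as we please. Repeating the list, we may assume that $N$ is even and large. Cutting off the Hamiltonians of the $\gamma_i$ yields maps $g_i\in G(5\B)$ which coincide with them on $4\B$. We may assume that all $g_j^{-1}g_i$ are $\frac32$-Lipschitz.

For an open set $U\subset2\B$ let $U^*$ be the set of interior points of $3\B$ at which $\mx1_U>300^{-2m}$, so that $|U^*|\leq C|U|$. Let $\Phi(U)$ be the set of interior points $z$ of $2\B$ for which
\[
P^21_{U^*}(z)=N^{-2}\,\#\{(i,j):g_j^{-1}g_i(z)\in U^*\}>\kappa'.
\]
This set is open. If $|U|\leq2\delta$ and $\delta$ is small, Chebyshev's inequality gives $|\Phi(U)|\leq C\alpha\kappa'^{-2}|U|\leq\frac12|U|$. The operation $\Phi$ is monotone and commutes with increasing unions. Hence the sets $U_{k+1}=U_0\cup\Phi(U_k)$ increase to an open set $U$ with $|U|\leq2|U_0|$ and $\Phi(U)\subset U$.

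Let $W$ be a Whitney ball of $U$ meeting $\frac32\B$, and let $z\notin U$ be a point nearest to its centre. Then $z$ is interior to $2\B$ and $z\notin\Phi(U)$. Call $(i,j)$ \emph{bad} for $W$ if $g_i(12W)$ meets $g_j(12W')$ for some Whitney ball $W'$ with $\ell_{W'}\geq\ell_W$. In this case $g_j^{-1}g_i(z)\in180W'$, and hence $g_j^{-1}g_i(z)\in U^*$. So at most $\kappa'N^2$ pairs are bad for $W$. Moreover $g_j^{-1}g_i(12W)\subset48W'$, so that for a given pair each class contains at most one such $W'$.

At least $N/2$ indices $i$ belong to at most $2\kappa'N$ bad pairs $(i,j)$, and we assign $N/2$ of them to $W$. For each of these, $g_i(12W)$ meets at most $2C_0\kappa'N=\kappa N$ of the sets $g_j(12W')$ with $\ell_{W'}\geq\ell_W$, itself included. We can therefore colour the pairs one after another in order of decreasing radius.
\end{proof}

From now on the neighbourhood in Proposition \ref{prop:pack} is fixed, and sufficiently small in terms of $m$ and $r$.

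\section{Factoring out a Hamiltonian flow}

The path $t\mapsto f_{tS}$ has a velocity field which in general is only of class $C^{r-1}$. It gives no bound for the length of $f_S$. This section is devoted to the following substitute.

\begin{prop}\label{prop:split}
Let $B$ be a ball of radius at most $1$ and let $f\in G(B)$ have norm at most $\eps$. Then there are $e\in G(3B)$ with $\|e\|\leq C\eps^2$ and $g$ of length at most $C\eps$ in $3B$ such that $f\approx eg$ within $3B$, with constants depending only on $m$ and $r$. If $r\geq2$, then $f=eg$.
\end{prop}

By rescaling it suffices to treat $B=\B$.

\subsection{Approximation by flows}

In this subsection $p=\infty$ if $r\geq2$, and $p=2$ if $r=1$. For $r\geq2$ the next lemma is an instance of Alinhac's paracomposition \cite{Alinhac}.

\begin{lemma}\label{lem:para}
Let $S\in C^{r+1}$ be supported in $\B$. Let $\psi$ be a $C^r$-diffeomorphism supported in $2\B$, not necessarily symplectic, with $\|\psi\|\leq\eta$, where $\eta>0$ is small. Then there is a smooth function $H$ supported in $2\B$ with
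\[
\|H\|\leq C\|S\|,\qquad\|D^{r+1}H-(D^{r+1}S)\circ\psi\|_{L^p}\leq C\eta\|S\|.
\]
\end{lemma}

\begin{proof}
We may assume $\|S\|=1$. Let first $r\geq2$ and put $\psi_j=\psi*\rho_j$. Then
\[
|\psi_j-\psi|\leq C\eta4^{-j},\quad|D\psi_j-D\psi|\leq C\eta2^{-j},\quad|D^i\psi_j|\leq C\eta2^{j(i-2)}\quad(2\leq i\leq r+1),
\]
and $|D^k\Delta_jS|\leq C2^{j(k-r-1)}$ for $k\leq r+2$. By the chain rule
\[
D^{r+1}\bigl((\Delta_jS)\circ\psi_j\bigr)=\bigl((D^{r+1}\Delta_jS)\circ\psi\bigr)(D\psi,\dots,D\psi)+O(\eta2^{-j}).
\]
The errors are summable, and $\sum_{j\leq J}D^{r+1}\Delta_jS$ converges uniformly to $D^{r+1}S$. So $H=\sum_{j\leq J}(\Delta_jS)\circ\psi_j$ will do for large $J$.

Let now $r=1$. The field $\beta=(\nabla S)\circ\psi$ satisfies $D\beta=(D^2S)\circ\psi+O(\eta)$, so its curl is $O(\eta)$. Its integral is $O(\eta)$ too. Fourier expansion on the torus $\R^{2m}/(10\Z)^{2m}$ gives a function $H_0$ with $\|\beta-\nabla H_0\|_{W^{1,2}}\leq C\eta$. As $\beta$ vanishes outside $\frac54\B$, Poincar\'e's inequality allows us to subtract a constant from $H_0$ and cut off. After smoothing we have a function $H_1$ supported in $\frac32\B$ with
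\[
\|D^2H_1-(D^2S)\circ\psi\|_{L^2}\leq C\eta .
\]
By the maximal inequality the complement of $F=\{\mx(D^2H_1)\leq2\}$ has measure at most $C\eta^2$. The Hessian of $H_1^F$ is bounded by $C$ and equals that of $H_1$ on $F$. Thus a smooth function sufficiently $C^2$-close to $H_1^F$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:euler}
Let $f\in G(\B)$ have norm at most $\eps$. There is a step function $t\mapsto H_t$, whose values are smooth functions supported in $2\B$ with $\|H_t\|\leq C\eps$, such that its time-one map $h$ satisfies $\|D^r(fh^{-1}-\id)\|_{L^p}\leq C\eps^2$.
\end{lemma}

\begin{proof}
Write $f=f_S$, let $x$ be its midpoint map, and put $\Theta=(D^rX_S)\circ x$. Let $C_1\eps$ be the bound for $\|H\|$ supplied by Lemma \ref{lem:para} for this $S$. Consider all maps $k$ of length at most $C_1\eps$ in $2\B$. For each of them Lemma \ref{lem:para}, applied to $\psi=x\circ k^{-1}$, provides a smooth $H$ with $\|H\|\leq C_1\eps$ and
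\[
\|D^rX_H-\Theta\circ k^{-1}\|_{L^p}\leq C\eps^2 .
\]
The functions $\Theta\circ k^{-1}$ are bounded, equicontinuous and supported in $2\B$. After doubling $C$ we can therefore choose all these $H$ from a finite set.

Divide $[0,1]$ into equal intervals $[t_j,t_{j+1}]$, and define $H_t$ inductively on each of them as the function chosen for $k=h_{t_j}$. Only finitely many uniformly continuous tensors $D^rX_H$ can occur, and $|h_t-h_{t_j}|\leq C\eps|t-t_j|$. Since $h_{t_j}$ preserves volume, we obtain $\|(D^rX_{H_t})\circ h_t-\Theta\|_{L^p}\leq C\eps^2$ for all $t$ if the intervals are short enough. The claim follows from \eqref{eq:flow}, \eqref{eq:gen} and \eqref{eq:quot}.
\end{proof}

This proves Proposition \ref{prop:split} for $r\geq2$, with $g=h$ and $e=fh^{-1}$.

\subsection{The case $\boldsymbol{r=1}$}

For $r=1$ the error in Lemma \ref{lem:euler} is small only outside a set of small measure. We shall cut out that set and start again on each piece. The pieces inherit the modulus of continuity of $Df$ while their supports shrink, and so their norms tend to zero. Note that norms and lengths are now invariant under rescaling.

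Let $\dist$ be the distance of a right invariant Riemannian metric on $Sp(2m,\R)$. Near the identity we have
\begin{equation}\label{eq:right}
\dist(A_1A_2,A_1'A_2')\leq\dist(A_1,A_1')+C|A_2-A_2'|.
\end{equation}
If $x$ is the midpoint of $z$, then $Df_S(z)=\cay(D^2S(x))$, where the Cayley transform $\cay$ is a local diffeomorphism from symmetric to symplectic matrices. For small symmetric matrices $Y,Y',Z$ and $0\leq u\leq1$,
\begin{equation}\label{eq:contract}
\dist\bigl(\cay((1-u)Y+uZ),\,\cay((1-u)Y'+uZ)\bigr)\leq\dist\bigl(\cay(Y),\cay(Y')\bigr).
\end{equation}
Indeed, in the metric pulled back by $\cay$ the differential of $Y\mapsto(1-u)Y+uZ$ has norm at most $(1-u)(1+Cu|Z-Y|)\leq1$. It is essential that the first terms on the right of \eqref{eq:right} and \eqref{eq:contract} carry no constant.

Fix $f\neq\id$ in $G(\frac13\B)$ with $\|f\|\leq\eps$, and put
\[
w(t)=\sup_{|z-z'|\leq t}\dist(Df(z),Df(z')),\qquad \eps_k=\max_{0\leq j\leq k}2^{j-k}w(2^{-j}).
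\]
Then $\eps_0\leq C\eps$, $\frac12\eps_k\leq\eps_{k+1}\leq\eps_k$ and $\eps_k\to0$. The constant $K\geq10$ in the next definition will be chosen in the proof of Lemma \ref{lem:atom} and depends only on $m$.

\begin{dfn}
A \emph{$k$-atom} on a ball $B$ of radius $\ell\leq4^{-k}$ is a map $a\in G(B)$ with
\begin{equation}\label{eq:atom}
\dist(Da(z),Da(z'))\leq w(2^k|z-z'|)+K\eps_k\,|z-z'|/\ell\qquad\text{for all }z,z'.
\end{equation}
A \emph{$k$-layer} is a finite product of $k$-atoms and inverses of $k$-atoms on balls $B$ for which the balls $3B$ are disjoint.
\end{dfn}

Thus $f$ is a $0$-atom, and every $k$-layer has norm at most $CK\eps_k$.

\begin{lemma}\label{lem:atom}
Let $\delta'>0$ be given. If $\eps$ is small enough, then every $k$-atom $a$ on a ball $B$ satisfies
\[
a\approx_{\eps_k}e\,g\,l_1\cdots l_{2C_0}\quad\text{within }3B.
\]
Here $e\in G(3B)$ has norm $O(\eps_k^2)$, $g$ has length $O(\eps_k)$ in $3B$, and the $l_j$ are $(k+1)$-layers. The balls $B'$ of all these layers have total volume at most $\delta'|B|$, and in each layer the balls $10B'$ are disjoint and contained in $3B$. The constants depend only on $m$ and $\delta'$. The same holds for $a^{-1}$.
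\end{lemma}

\begin{proof}
The statement for $a^{-1}$ follows by inverting and reordering. We use the preceding results at the scale $\ell$ of $B$. In this proof the constants $C$ do not depend on $K$ or $\delta'$, and $C_K$ denotes constants depending on $m$ and $K$.

We first remove the factor $K$ from the norm. Write $a=f_S$, let $S'$ be the mollification of $S$ at scale $\ell/K$, and put $s=f_{S'}$. By \eqref{eq:atom}, $D^2S$ oscillates by at most $C\eps_k$ over distances $2\ell/K$. The midpoints of a point for $a$ and for $s$ differ by at most $CK\eps_k\ell\leq\ell/K$. Hence $|Da-Ds|\leq C\eps_k$, and $\|as^{-1}\|\leq C\eps_k$. Since $|D^3S'|\leq C_K\eps_k/\ell$, we have $|D^2s|\leq C_K\eps_k/\ell$, and the smooth path $f_{tS'}$ shows that $s$ has length at most $C_K\eps_k$.

Apply Lemma \ref{lem:euler} to $as^{-1}$, obtaining $H_t$ and $h_t$, and put $e_1=as^{-1}h_1^{-1}$. This map has norm at most $C\eps_k$. For a large parameter $A$ let
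\[
F_1=\{\mx(De_1-1)\leq A\eps_k^2\},\qquad F_t=h_th_1^{-1}(F_1),\qquad F=e_1(F_1).
\]
The complements of these sets have measure at most $CA^{-2}|B|$. Corollary \ref{cor:trunc} gives a map $e_2=e_1^{F_1}$ of norm at most $CA\eps_k^2$ which agrees with $e_1$ on $F_1$. Let $\bar h_t$ be the flow of the truncated Hamiltonians $H_t^{F_t}$. These are piecewise continuous in $t$, so $\bar h_1$ has length at most $C\eps_k$. They have the same $2$-jets as $H_t$ along the trajectories starting in $F_0$. By the variational equation and \eqref{eq:action}, $\bar h_1$ agrees with $h_1$ on $F_0$. Consequently
\[
b=a\varphi,\qquad\text{where}\quad\varphi=s^{-1}\bar h_1^{-1}e_2^{-1},
\]
agrees with the identity on $F$. It has norm at most $C\eps_k$. Lemma \ref{lem:cut}, applied to $b=f_T$, gives
\[
a=b_0\,l_1\cdots l_{2C_0}\,e_2\,\bar h_1\,s .
\]
We put $e=b_0e_2$ and $g=\bar h_1s$. If $A$ is large in terms of $K$ and $\delta'$, the assertions about supports and volumes hold for the balls $B'=4W$, and $\ell_W/\ell$ is as small as we wish. In particular $4\ell_W\leq4^{-k-1}$.

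It remains to verify \eqref{eq:atom} for the maps $a'=f_{T_W}$. The bi-Lipschitz map $\bar h_t$ takes $F_0$ to $F_t$, so the distance from $\bar h_t(z)$ to $F_t$ stays comparable to $d_{F_0}(z)$. The bound on third derivatives in Lemma \ref{lem:trunc} and the second variational equation give $|D^2\bar h_1|\leq C\eps_k/d_{F_0}$. We also have $|D^2e_2|\leq C\eps_k/d_{F_1}$. Therefore, on $5W$,
\[
|D^2\varphi|\leq C\eps_k/\ell_W+C_K\eps_k/\ell\leq C\eps_k/\ell_W .
\]
Let $z,z'\in4W$, let $x,x'$ be their midpoints for $a'$, and let $y,y'\in5W$ be the points whose midpoints for $b$ are $x,x'$. In \eqref{eq:cut} we replace $u(x')$ and $Q(x')$ by $u(x)$ and $Q(x)$, using the Lipschitz bounds. Then we apply \eqref{eq:contract} with $u(x)Z=Q(x)$, so that $|Z|\leq C\eps_k$, and finally \eqref{eq:right}. This gives
\begin{align*}
\dist(Da'(z),Da'(z'))&\leq\dist(Db(y),Db(y'))+C\eps_k|z-z'|/\ell_W\\
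&\leq\dist\bigl(Da(\varphi y),Da(\varphi y')\bigr)+C\eps_k|z-z'|/\ell_W\\
&\leq w(2^{k+1}|z-z'|)+C_2\,\eps_k|z-z'|/\ell_W .
\end{align*}
In the last step we used $|\varphi y-\varphi y'|\leq2|z-z'|$ and $K\ell_W\leq\ell$. For arbitrary $z,z'$ the inequality follows by projecting to the nearest points of $4W$, which does not change $Da'$. The constant $C_2$ is independent of $K$. As $\eps_k\leq2\eps_{k+1}$, the map $a'$ is a $(k+1)$-atom on $4W$ if $K\geq8C_2$.
\end{proof}

Lemma \ref{lem:atom} multiplies the number of layers by $2C_0$. Proposition \ref{prop:pack} reduces it again.

\begin{proof}[Proof of Proposition \ref{prop:split} for $r=1$]
Cover $2\B$ by $C_3$ balls of radius $\frac14$. Apply Proposition \ref{prop:pack} with $\kappa=1/(4C_0C_3)$, and put $N_0=C_3\kappa N\geq1$. Starting from $f_0=f$, we construct maps $f_k$, each a product of at most $N_0$ $k$-layers whose balls satisfy $3B\subset2^{-k}\B$.

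Given $f_k$, we magnify the picture by $2^k$. Lemma \ref{lem:atom}, applied to every atom, gives $f_k\approx_{\eps_k}e_kh_kf'$. Here $\|e_k\|=O(\eps_k^2)$, the map $h_k$ has length $O(\eps_k)$, and $f'$ is a product of at most $2C_0N_0=N/2$ layers of $(k+1)$-atoms. Let $U_0$ be the union of the interiors of the balls $10^4B'$, where $B'$ runs through the balls of these layers. For a choice of $\delta'$ depending only on $m$ we have $|U_0|\leq\delta$ and $U_0\subset2\B$. Attach to each $B'$ a Whitney ball $W$ of the resulting set $U$ which contains the centre $c$ of $B'$. Then $10B'\subset2W$. If $B'$ belongs to the $j$-th layer, let $i$ be the $j$-th index assigned to $W$, and replace the corresponding factor $a$ by its translate with centre $g_i(c)$.

We claim that this does not change the class of the product. The map $z\mapsto g_i^{-1}(z-c+g_i(c))$ fixes $c$ and, after rescaling $B'$ to unit size, is $C^3$-close to the identity on $3B'$. Cutting off a local generating function gives a map $\varphi\in G(2B')$, bounded in $C^2$ at that scale, which coincides with it on $B'$. The translate of $a$ is $g_i\varphi a\varphi^{-1}g_i^{-1}$. By Lemma \ref{lem:conj} we have $\varphi a\varphi^{-1}\approx_{\eps_k}a$ within $10B'$, and in each layer these balls are disjoint. Sorting the factors by $j$ and $i$ leaves $O(1)$ conjugations by the maps $g_i$, to which Lemma \ref{lem:conj} applies again. This proves the claim.

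The translate of $3B'$ lies in $g_i(10B')\subset g_i(12W)$. Hence the translated factors of any one colour form a single layer. We divide each of these layers into $C_3$ parts according to the position of the centres, and translate each part so that its centres lie in $\frac14\B$. This produces at most $C_3\kappa N=N_0$ layers with $3B'\subset\frac12\B$. Undoing the magnification, we let $f_{k+1}$ be their product. Then $f_k\approx_{\eps_k}e_kh_kf_{k+1}$ within $2^{-k}R\B$, where $R$ and all constants depend only on $m$.

Lemma \ref{lem:stack}, applied to the magnified maps, gives $f\approx eg$ with $e=\prod\hat e_k$ and $g=\prod\hat h_k$. We have $\|e\|\leq C\eps^2$. The Hamiltonians of the $\hat h_k$ have disjoint supports and norms $O(\eps_k)$, so $g$ has length at most $C\eps$. This proves the proposition for maps supported in $\frac13\B$, with $3\B$ replaced by a ball $R'\B$, where $R'$ depends only on $m$. A general element of $G(\B)$ is fragmented into $C$ maps supported in balls of radius $1/(3R')$ with centres in $\B$, and we apply the rescaled statement to each of them.
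\end{proof}

\section{The group $\boldsymbol{\Ham^r(M)}$}

We return to arbitrary $r\geq1$.

\subsection{Reduction of the norm}

\begin{prop}\label{prop:reduce}
Let $q>0$. If $\eps$ is small enough, then for every $f\in G(\B)$ with $\|f\|\leq\eps$ and $\Cal(f)=0$ there is $f'\in G(\frac12\B)$ with $\|f'\|\leq q\eps$ and $f\approx f'$. The constants depend only on $m$, $r$ and $q$.
\end{prop}

\begin{proof}
The parameters are chosen in the following order. First comes a small $t>0$, depending on $q$. Then we put $\kappa=t^{2m+r+2}$ and take $N$, $\delta$ and $g_i$ from Proposition \ref{prop:pack}. Then comes a large integer $L$, and finally $\eps$. Since rescaling preserves ratios of norms, we may assume $f\in G(t\B)$ and look for $f'\in G(\frac t2\B)$.

\emph{Step 1: averaging.} By Proposition \ref{prop:split} we have $f\approx e\,h_L\cdots h_1$, where all factors are supported in $3t\B$, $\|e\|\leq C\eps^2$ and $\|h_l\|\leq C\eps/L$. Write $h_l=\id+u_l=f_{S_l}$ and $S=\sum S_l$. Then $\|S\|_{L^1}\leq Ct^{2m+r+1}\eps$. Since $\Cal(f)=0$, \eqref{eq:gen} gives $\int S=O(\eps^2)$.

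Let $y_1,\dots,y_L$ be independent random vectors with a fixed smooth density $\varrho$ supported in $\frac12\B$. Let $h'_l$ be the translate of $h_l$ by $y_l$, and put $h=h_L'\cdots h_1'\in G(\B)$. Then $f\approx eh$ and $\|h\|\leq C\eps$. By \eqref{eq:prod},
\[
D^r(h-\id)(z)=\sum_{l=1}^L(D^ru_l)(z_{l-1}-y_l)+O(\eps^2),\qquad z_{l-1}=h'_{l-1}\cdots h'_1(z).
\]
The point $z_{l-1}=z+O(\eps)$ depends only on $z$ and $y_1,\dots,y_{l-1}$. Given these, the expectation of the $l$-th term is
\[
(u_l*D^r\varrho)(z_{l-1})=(X_{S_l}*D^r\varrho)(z)+O(\eps^2).
\]
The sum of the conditional expectations is therefore bounded by
\[
C\,|S*D^{r+1}\varrho|+O(\eps^2)\leq Ct\|S\|_{L^1}+C\Bigl|\int S\Bigr|+O(\eps^2)\leq C\kappa\eps .
\]
What remains is a sum of $L$ martingale differences, each bounded by $C\eps/L$, and its mean square is at most $C\eps^2/L$. Integrating over $z$, we find a choice of the $y_l$ for which
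\begin{equation}\label{eq:mean}
|D^r(h-\id)|\leq C\kappa\eps+\xi,\qquad\supp\xi\subset\B,\quad\|\xi\|_{L^2}^2\leq C\eps^2/L .
\end{equation}

\emph{Step 2: dispersion.} The set $U_0=\{\mx\xi>\kappa\eps\}$ has measure at most $C/(\kappa^2L)$. For large $L$ Proposition \ref{prop:pack} applies to it. Let $F$ be the complement of the resulting set $U$. By Corollary \ref{cor:trunc} we have $h=h^Fb$, where $\|h^F\|\leq C\kappa\eps$, and $b$ has norm at most $C\eps$ and agrees with the identity on $F$.

Cut $b$ by Lemma \ref{lem:cut} and apply Proposition \ref{prop:split} to every piece. In each class the balls $12W$ are disjoint. Up to equivalence and a factor of norm $O(\eps^2)$, the map $b$ is thus the product, over the $C_0$ classes, of maps $\prod_Wk_W$, where $k_W$ has length at most $C\eps$ in $12W$. Only balls meeting $\frac32\B$ occur. Write $k_W$ as a product of $N/2$ factors of norm at most $C\eps/N$, and conjugate the $j$-th of them by $g_i$, where $i$ is the $j$-th index assigned to $W$.

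If we sort the factors by class, by $j$, by $i$ and by colour, we obtain $O(1)$ groups. So the conjugations, and a subsequent reordering by colour, preserve equivalence. The conjugated factors of one colour have disjoint supports, and their product has norm at most $C\eps/N$. There are at most $\kappa N$ colours. Altogether $f\approx f''$, where $f''\in G(3\B)$ and $\|f''\|\leq C\kappa\eps$.

\emph{Step 3: rolling up.} Fragment $f''$ into at most $Ct^{-2m}$ maps of norm at most $Ct^{-r-1}\kappa\eps$, supported in balls of radius $t/2$. Let $f'$ be the product of their translates to $\frac t2\B$. Then $f\approx f'$ and
\[
\|f'\|\leq Ct^{-2m-r-1}\kappa\eps+O(\eps^2)=Ct\eps+O(\eps^2).
\]
This is at most $q\eps$ if $t$, and then $\eps$, is small enough.
\end{proof}

\subsection{Local perfectness and simplicity}

\begin{thm}\label{thm:local}
For all integers $m,r\geq1$ there are constants $\eps_*>0$, $R$ and $C$ with the following property. Every $f\in G(\B)$ with $\|f\|\leq\eps_*$ and $\Cal(f)=0$ is a product of at most $C$ commutators of elements of $G(R\B)$ of norm at most $C\|f\|^{1/2}$.
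\end{thm}

\begin{proof}
Put $q=4^{-r}$, $\eps=\|f\|$ and $f_0=f$. Suppose that $f_k\in G(\B)$ has norm at most $q^k\eps$ and Calabi invariant zero. Let $f_k'$ be given by Proposition \ref{prop:reduce}, and put $f_{k+1}=(f_k')^{\langle2\rangle}\in G(\B)$. This map has norm at most $q^{k+1}\eps$, and its Calabi invariant is zero because $\Cal$ vanishes on commutators. Lemma \ref{lem:stack} with $\eta_k=q^k\eps$ and $p_k=\id$ gives $f\approx\id$.
\end{proof}

Smooth one-parameter groups realize all small values of $\Cal$. After rescaling we obtain the following.

\begin{cor}\label{cor:local}
For any ball $B$, every sufficiently small element of $G(B)$ is the product of a smooth Hamiltonian diffeomorphism supported in $B$ and of commutators in the identity path component of $G(RB)$.
\end{cor}

Let now $(M,\omega)$ be a closed connected symplectic manifold of dimension $2m$. We call a continuous path of symplectic $C^r$-diffeomorphisms, starting at the identity, \emph{Hamiltonian} if its flux vanishes at all times. This means that the cylinder swept out by any loop up to any time has symplectic area zero. The endpoints of such paths form the group $\Ham^r(M)$. If $H^1(M;\R)=0$, it is the whole identity component of the group of symplectic $C^r$-diffeomorphisms. Banyaga's theorem \cite{Banyaga} states that the group $\Ham^\infty(M)$ of smooth Hamiltonian diffeomorphisms is simple.

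In a Weinstein neighbourhood of the diagonal, symplectic $C^r$-diffeomorphisms near the identity correspond to closed one-forms of class $C^r$, whose periods are the areas just described. Subdividing a Hamiltonian path shows that $\Ham^r(M)$ is generated by the maps corresponding to exact forms $dS$ with $S$ arbitrarily small in $C^{r+1}$. These can be fragmented as in Section \ref{sect:gen}. So for any finite family of Darboux balls whose interiors cover $M$, the group is generated by arbitrarily small elements supported in these balls.

\begin{thm}\label{thm:simple}
For every closed connected symplectic manifold $M$ of positive dimension and every integer $r\geq1$, the group $\Ham^r(M)$ is simple.
\end{thm}

\begin{proof}
We use the classical displacement argument, cf.\ \cite{Epstein}. If $a,b$ are supported in a set which $g$ moves off itself, then
\begin{equation}\label{eq:displace}
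[a,b]=[[a,g],b],
\end{equation}
so $[a,b]$ lies in every normal subgroup containing $g$.

Let $\cn\neq\{\id\}$ be normal in $\Ham^r(M)$. Some element of $\cn$ displaces a ball. By \eqref{eq:displace}, $\cn$ contains a nontrivial element of $\Ham^\infty(M)$, and by Banyaga's theorem it contains all of $\Ham^\infty(M)$. Cover $M$ by the interiors of finitely many Darboux balls $B$ which are so small that $RB$ lies in the chart and is displaced by an element of $\Ham^\infty(M)$. By Corollary \ref{cor:local} and \eqref{eq:displace}, $\cn$ contains all sufficiently small elements of each $G(B)$. These generate $\Ham^r(M)$.
\end{proof}

\section{The Hamiltonian supergroup $\boldsymbol{\SHam^r(\cm)}$}

Let $\cm$ be a supermanifold of dimension $2m|n$ with an even symplectic form, whose underlying manifold $M$ is closed and connected. Let $E\to M$ be the vector bundle of rank $n$ associated with $\cm$. In Darboux coordinates $(x,\theta)$, which exist by \cite{Kostant}, the Poisson bracket is the sum of the usual bracket in $x$ and of a bracket in $\theta$ determined by $\{\theta_i,\theta_j\}=\pm\delta_{ij}$. We describe supergroups by their points over the Grassmann algebras $\Lambda$, with odd generators $\tau_1,\tau_2,\dots$, as in \cite{SW}.

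\subsection{Definition}

The nilpotent factors of $\sdiff(\cm)(\Lambda)$ found in \cite{SW} act by Taylor expansion, which consumes one derivative for every two odd variables. This dictates the meaning of finite differentiability. Let $\eta$ run through the monomials in the $\theta_j$ and $\tau_i$, and let $|\eta|$ be the degree. We denote by $\mathcal O^r(\Lambda)$ and $\mathfrak n(\Lambda)$ the Banach spaces of global sections which locally have the form $\sum a_\eta(x)\eta$, where
\begin{align*}
\mathcal O^r(\Lambda):&\qquad 0\leq|\eta|\leq2r+1,&&a_\eta\in C^{r-\lfloor|\eta|/2\rfloor},\\
\mathfrak n(\Lambda):&\qquad |\eta|\in\{2,4,\dots,2r+2\},&&a_\eta\in C^{r+1-|\eta|/2}.
\end{align*}
Monomials of higher degree are set to zero. These conditions do not depend on the chart, since under a change of coordinates a derivative of order $j$ of $a_\eta$ appears only in degrees at least $|\eta|+2j$. The bracket in $x$ adds degrees and costs one derivative, while the bracket in $\theta$ lowers the sum of the degrees by two and costs none. It follows that $\mathfrak n(\Lambda)$ is a Banach--Lie algebra, acting by bounded derivations on the algebra $\mathcal O^r(\Lambda)$. We write $\exp H$ for the automorphism $\exp\{H,\cdot\}$.

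\begin{dfn}
$\SHam^r(\cm)(\Lambda)$ is the group of automorphisms of $\mathcal O^r(\Lambda)$ generated by the maps $\exp H$ with $H\in\mathfrak n(\Lambda)$ and by the substitutions $(x,\theta)\mapsto(f(x),\theta)$. Here $B$ is any ball in a Darboux chart and $f$ lies in the identity path component of $G(B)$. An element is \emph{smooth} if it is a product of generators with smooth $H$ and $f$.
\end{dfn}

This is functorial in $\Lambda$, so $\SHam^r(\cm)$ is a supergroup in the sense of \cite{SW}. By fragmentation, each of its groups of points maps onto $\Ham^r(M)$.

\subsection{Normal subgroups and abelian quotients}

For the nilpotent part we need the linear counterpart of Theorem \ref{thm:local}, in every class below $r$.

\begin{lemma}\label{lem:linear}
There is $R'=R'(m,r)$ with the following property. Let $0\leq s\leq r$, and let $a\in C^s$ be supported in a ball $B$ and have integral zero. Then $a$ is a finite sum of terms $v\circ g-v$, where $v\in C^s$ is supported in $R'B$ and $g$ lies in the identity path component of $G(R'B)$.
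\end{lemma}

\begin{proof}
We follow the proof of Proposition \ref{prop:reduce} with sums in place of products, using the norm $|a|_s=\sup|D^sa|$. Suppose that $\supp a\subset t\B$ and $|a|_s=1$, and put $\kappa=t^{2m+s+1}$. Then $|a*D^s\varrho|\leq C\kappa$. As in \eqref{eq:mean}, the mean $\bar a$ of $L$ suitable translates satisfies $|D^s\bar a|\leq C\kappa+\xi$ with $\|\xi\|_{L^2}^2\leq C/L$. Take $F$ as in Step 2. Then $|\bar a^F|_s\leq C\kappa$, and $\bar a-\bar a^F=\sum_W\phi_W(\bar a-\bar a^F)$ converges in $C^s$, with terms of norm at most $C$. Divide each term into $N/2$ equal parts and transport them by the assigned maps $g_i$. The sum then has norm at most $C\kappa$. Cutting with a partition of unity and translating, we reach a function of norm at most $Ct$ supported in $\frac t2\B$.

We rescale and iterate. For $B=\B$ and $q=2^{-2r-1}$ this gives functions $a_k$ supported in $\B$, with $a_0=a$ and $|a_k|_s\leq q^k|a|_s$, such that $a_k(x)-a_{k+1}(2x)$ is a sum of $O(1)$ terms $v\circ\gamma-v$ with $|v|_s=O(q^k|a|_s)$. Each $\gamma$ is a cut-off translation or one of the $g_i^{\pm1}$, up to a fixed rescaling, and so is the time-one map of an autonomous flow with uniform smooth bounds. For $p=p_02^{kr}$ we have
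\[
v\circ\gamma-v=v'\circ\gamma^{1/p}-v',\qquad v'=\sum_{0\leq j<p}v\circ\gamma^{j/p}.
\]
After rescaling by $2^{-k}$, the map $\gamma^{1/p}$ has norm $O(2^{-k}/p_0)$, and $v'$ has norm $O(2^{-k}p_0|a|_s)$. Place the $k$-th relation in the shell $2^{-k}\Sigma$ as in Lemma \ref{lem:stack}, treating the translations used there in the same way. For large $p_0$ we can sum separately over even and odd $k$. The left hand sides telescope to a translate of $a$, and the right hand sides combine to finitely many terms of the required form.
\end{proof}

Let $\Lambda^{n,r}\subset\Lambda$ be the span of the monomials $\tau_I$ with $|I|\equiv n\pmod 2$ and $0<|I|\leq2r+2-n$.

\begin{thm}\label{thm:super}
Let $r\geq1$ and $\cg=\SHam^r(\cm)$.
\begin{enumerate}
\item[(a)] Every normal subgroup of $\cg(\Lambda)$ which acts nontrivially on $M$ contains the commutator subgroup.
\item[(b)] Every element of $\cg(\Lambda)$ is a product of commutators and a smooth element.
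\item[(c)] If $n\geq1$ and $E$ is orientable, the Berezin integral induces an isomorphism
\[
\cg(\Lambda)^{\ab}\cong\cg(\R)^{\ab}\times\Lambda^{n,r}.
\]
If $E$ is not orientable, then $\cg(\Lambda)^{\ab}\cong\cg(\R)^{\ab}$. If $n=0$, then $\cg(\Lambda)$ is perfect.
\end{enumerate}
\end{thm}

\begin{proof}
A partition of unity writes $H\in\mathfrak n(\Lambda)$, linearly and continuously, as a sum $H_1+\dots+H_p$ of terms $a\eta$ supported in arbitrarily small Darboux balls. The map sending $H$ to the Campbell--Hausdorff product of $H_1,\dots,H_p$ has the identity as its derivative at zero, so it is locally surjective. Together with fragmentation this shows that $\cg(\Lambda)$ is generated by maps $\exp(a\eta)$ and by small substitutions, all supported in arbitrarily small balls.

A normal subgroup as in (a) maps onto $\Ham^r(M)$ by Theorem \ref{thm:simple}. So it displaces every set of sufficiently small diameter. Two of our generators either have disjoint supports or are supported in a common set of this kind. Now \eqref{eq:displace} proves (a).

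For a substitution, (b) is Corollary \ref{cor:local}. For a fixed even monomial $\eta\neq1$ we have $\{a\eta,a'\eta\}=0$, so $a\mapsto\exp(a\eta)$ is a homomorphism. It takes $v\circ g-v$ to a commutator. Every $a$ is the sum of a smooth function and one of integral zero, so (b) follows from Lemma \ref{lem:linear}.

For (c) let $\mathfrak i\subset\mathfrak n(\Lambda)$ be the nilpotent ideal of terms containing some $\tau_i$. As in \cite{SW} we have $\cg(\Lambda)=\exp(\mathfrak i)\rtimes\cg(\R)$. The commutator subgroup of $\exp(\mathfrak i)$ is $\exp[\mathfrak i,\mathfrak i]$. Hence $\cg(\Lambda)^{\ab}\cong\cg(\R)^{\ab}\times\mathfrak i/Z$, where the additive group $Z$ is generated by $[\mathfrak i,\mathfrak i]$, by the differences $\varphi^*H-H$ with $\varphi\in\cg(\R)$, and by the elements which act trivially.

Consider a term $a\,\theta_J\tau_I\in\mathfrak i$ supported in a small Darboux ball, and let $\chi$ be a cutoff equal to $1$ near that ball. If $i\in J$ and $j\notin J$, then $\exp(c\chi\theta_i\theta_j)$ acts near the ball by a rotation, possibly hyperbolic, of the $(\theta_i,\theta_j)$-plane. For small $c\neq0$ this has no eigenvalue $1$, so the term lies in $Z$. If $J=\emptyset$, $n\geq1$ and $i\in I$, the term equals $\pm\{a\theta_1\tau_{I\setminus i},\chi\theta_1\tau_i\}\in Z$. If $J=\{1,\dots,n\}$, it lies in $Z$ whenever $\int a=0$, by Lemma \ref{lem:linear}.

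Thus the class in $\mathfrak i/Z$ of a section supported in a small ball depends only on its Berezin integral, computed in the chart. This integral lies in $\Lambda^{n,r}$. A change of Darboux coordinates has Berezinian $\pm1$, according to its effect on the orientation of $E$. Since $M$ is connected, $\mathfrak i/Z$ is a quotient of $\Lambda^{n,r}$. If $E$ is not orientable, every class equals its negative, and so the divisible group $\mathfrak i/Z$ vanishes. If $n=0$, it vanishes because the constants $\tau_I$ act trivially and have nonzero integral; moreover $\cg(\R)=\Ham^r(M)$ is then perfect by Theorem \ref{thm:simple}.

Finally, let $E$ be oriented and $n\geq1$. Then the Berezin integral is a well defined surjection $\mathfrak i\to\Lambda^{n,r}$. It vanishes on brackets and is invariant under the substitutions, which preserve volume. It also vanishes on elements which act trivially, since these do not depend on $\theta$. So it vanishes on $Z$, and $\mathfrak i/Z\cong\Lambda^{n,r}$.
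\end{proof}

For $n\geq1$ we have not computed $\cg(\R)^{\ab}$. By (b), each of its classes is represented by a smooth automorphism of $\cm$.

\end{document}
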